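\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{fact}[subsection]{Fact}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathrm H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fu}{\mathfrak u}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\glob}{\mathrm{glob}}
\newcommand{\BK}{\mathrm{BK}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
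\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}

\title[Unconditional bounds on the Chabauty--Kim locus]{Unconditional Bounds on the Chabauty--Kim Locus of Curves of Higher Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X/\Q$ be a smooth projective curve of genus $g\geq2$ with good reduction at $p$. Without assuming any conjecture, we show that its $p$-adic Chabauty--Kim locus has at most $\exp\bigl((10g)^{14}(r+1)\log^2(pN)\bigr)$ points, where $r$ is the $p^\infty$-Selmer rank of the Jacobian and $N$ is the product of the bad primes. The bound of Betts--Corwin--Leonhardt assumes the Bloch--Kato Conjecture and is doubly exponential in $r$. Under that conjecture, we also replace their product of component numbers by a factor which is quasi-polynomial in the number of bad primes.
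\end{abstract}

\maketitle

\section{Introduction}

Let $X/\Q$ be a smooth projective geometrically connected curve of genus $g\geq2$ with a rational base point, and fix a prime $p$ at which $X$ has good reduction. Kim's non-abelian Chabauty method \cite{Kim09} produces a set $X(\Q_p)_\infty$ lying between $X(\Q)$ and $X(\Q_p)$, called the \emph{Chabauty--Kim locus}. Write $J$ for the Jacobian of $X$ and $r$ for its $p^\infty$-Selmer rank, which is the Mordell--Weil rank if the Tate--Shafarevich Conjecture holds. Betts, Corwin and Leonhardt \cite[Theorem~1.1]{BCL} deduced from the Bloch--Kato Conjecture that
\begin{equation}\label{eq:BCL}
\#X(\Q_p)_\infty\leq\kappa_p\cdot(p+1+2g\sqrt p)\cdot\prod_\ell n_\ell\cdot(4g-2)^{2^{2r+4}}\cdot(2g)^{2^{4r+7}}\,.
\end{equation}
Here $\kappa_p<5$, and $n_\ell$ counts the components of the fibre at $\ell$ of the minimal regular model. We prove a bound which needs no conjecture and is singly exponential in $r$. Let $N$ be the product of the primes of bad reduction of $X$.

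\begin{theorem}\label{thm:main}
For every such $X$ and $p$,
\[
\#X(\Q_p)_\infty\leq\exp\bigl((10g)^{14}\cdot(r+1)\cdot\log^2(pN)\bigr)\,.
\]
\end{theorem}

The rank can be eliminated, leaving a bound which is quasi-polynomial in $N$.

\begin{corollary}\label{cor:main}
For every such $X$ and $p$,
\[
\#X(\Q_p)_\infty\leq\exp\bigl((10g)^{17}\cdot p^{8g^2}\cdot\log^3(pN)\bigr)\,.
\]
\end{corollary}

Explicit bounds on Chabauty loci begin with Coleman \cite{Col}. They were extended to quadratic Chabauty by Balakrishnan--Dogra \cite{BaD}, and to arbitrary depth by Betts \cite{Bet}, whose theorem underlies \eqref{eq:BCL}. Unconditional finiteness of $X(\Q_p)_\infty$ was proved for curves with CM Jacobian and suitable $p$ by Coates--Kim \cite{CK}, and very recently for all $X$ and odd $p$ by Zehavi \cite{Zeh}. In both proofs, the depth at which finiteness sets in depends on annihilators of an Iwasawa module and is not made explicit. Our proof does not use these finiteness theorems.

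\begin{remark}
Theorem~\ref{thm:main} is of interest as a statement about the Chabauty--Kim locus. For the subset $X(\Q)$, a bound $c(g)^{r+1}$ is known by work of Dimitrov--Gao--Habegger and K\"uhne \cite{DGH,Kuh}, made explicit by Yu--Yuan--Zhou \cite{YYZ}. Kim's Conjecture \cite[Conjecture~3.1]{BDKW} would give the same bound for $X(\Q_p)_\infty$. We do not reach this. The dependence on $N$ enters our argument through the class numbers of division fields of $J$, and we do not know how to remove it.
\end{remark}

\subsection{Bounds under the Bloch--Kato Conjecture}

The method also improves \eqref{eq:BCL} under the hypothesis made in \cite{BCL}. We need only the following part of that hypothesis.

\begin{conjecture}[Bloch--Kato]\label{conj:BK}
If $W$ is a direct summand of $(V_pJ)^{\otimes k}$ with $k\geq2$, then $\HH^1_f(G_\Q;W^\vee(1))=0$.
\end{conjecture}

Let $S$ be the set of primes $\ell$ with $n_\ell>1$, and put $s=\#S$.

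\begin{theorem}\label{thm:BK}
Assume Conjecture~\ref{conj:BK}. Then
\[
\#X(\Q_p)_\infty\leq\#X(\F_p)\cdot\exp\Bigl(1536\cdot(r+1)\cdot\bigl(6g+\log(r+s+1)\bigr)^2\Bigr)\,.
\]
\end{theorem}

\begin{remark}
The factor $\prod_\ell n_\ell$ in \eqref{eq:BCL} is at least $2^s$, and is not bounded in terms of $s$. The bound in Theorem~\ref{thm:BK} sees the bad fibres only through $s$, and is subexponential in $s$. As for the genus, Coleman's argument applies when $r<g$, so the case of interest is $g\leq r$. There our exponent is $O(r^3+r\log^2(s+2))$. For very small $r$ and $\prod_\ell n_\ell$, the bound \eqref{eq:BCL} can still be numerically smaller.
\end{remark}

Both theorems are proved using the metabelian quotient $U$ of the fundamental group, truncated at a suitable depth. This is the quotient studied in \cite{CK}. Put $D=\dim[U,U]$. There are three steps.

First, we show that the local Selmer groups of $[U,U]$ exceed the global ones in dimension by a definite proportion of $D$, for some $D$ polynomial in $pN$. The class number bound for $\Q(J[p^n])$ comes very close to this: it would bound the relevant $\HH^2$ by about $D/2$, and we need strictly less. We gain the difference by studying a connecting homomorphism modulo $p^{2n}$, and pass to characteristic zero by comparing two filtrations on $\Z_p[[T_pJ]]$.

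Second, because $[U,U]$ is abelian, the localisation map is affine-linear in all but $r$ of the coordinates on the Selmer scheme. Counting functions, in the spirit of \cite{Bro,Bet}, then gives an equation for its image whose degree is only of order $r\log D$ for fixed $g$.

Third, this equation comes from a unipotent connection of rank $D^{O(r\log D)}$. In an appendix we bound the number of zeroes of a Coleman function polynomially in the rank of its connection.

\section{Comparing the local and global Selmer dimensions}

Put $d=2g$ and $E=T_pJ$. Through the Weil pairing, $G_\Q$ acts on $E$ via $\GSp(E)$. Let $T$ be the set of primes dividing $pN$. For a number field $L$, write $G_{L,T}$ for the Galois group of its maximal extension unramified outside $T$ and $\infty$. Let $A=\bigoplus A_k$ be the symmetric algebra of $E$ over $\Z_p$, and put $a_k=\sum_{i<k}\rk A_i$. Thus
\begin{equation}\label{eq:a}
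\frac{k^d}{d!}\leq a_k=\binom{k+d-1}{d}\leq\frac{(k+d)^d}{d!}\,.
\end{equation}

For an integer $K\geq d$, let $U$ be the largest quotient of the $\Q_p$-pro-unipotent \'etale fundamental group of $X_{\overline\Q}$ which is metabelian and nilpotent of class at most $K+1$. Let $\fu=\fu^1\supseteq\fu^2\supseteq\dots$ be the descending central series of its Lie algebra, and put $V_k=\fu^k/\fu^{k+1}$. Then $V_1=E\otimes\Q_p$.

To describe the other $V_k$, let $\theta\in\bigwedge^2E$ be dual to the Weil pairing. Using the Koszul differential, define the graded $A$-module
\[
C=\bigoplus_{k\geq0}C_k=\operatorname{coker}\Bigl(A\otimes{\textstyle\bigwedge^3}E\to A\otimes\bigl({\textstyle\bigwedge^2}E/\Z_p\theta\bigr)\Bigr)\,.
\]
It is generated by $C_0$, whose rank $b=\binom d2-1$ satisfies $5\leq b\leq2g^2$. The module of relations $\cR=\ker(A\otimes C_0\to C)$ is generated in degree $1$.

\begin{lemma}\label{lem:C}
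The $A$-module $C$ is torsion-free. For $0\leq k<K$ we have $V_{k+2}\cong C_k\otimes\Q_p$, and in the Grothendieck group of Galois representations
\[
[C_k]=[A_{k+1}\otimes E]-[A_{k+2}]-[A_k(1)]\,.
\]
\end{lemma}

\begin{proof}
The Koszul complex is exact, so $C\cong\ker(A\otimes E\to A)/A\theta'$, where $\theta'$ is the image of $\theta$. This gives the formula. In a symplectic basis, the coordinates of $\theta'$ are the $d$ variables up to sign. They have no common factor in the factorial ring $A$, so $(A\otimes E)/A\theta'$ is torsion-free.

The graded Lie algebra of a surface group is free modulo the single relation $\theta$ \cite{Lab}. Since surface groups are $1$-formal, passing to the associated graded commutes with taking the metabelian quotient \cite{PS}. Finally, the derived subalgebra of the free metabelian Lie algebra on $V_1$ is generated over $\Sym V_1$ by $\bigwedge^2V_1$, subject to the Jacobi relations $\bigwedge^3V_1$. This identifies $V_{k+2}$ with $C_k\otimes\Q_p$.
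\end{proof}

Put
\[
D=D(K)=\sum_{k<K}\rk C_k\,,\qquad B=\binom{K+g-1}{g}\,.
\]
So $B$ is the number of monomials of degree less than $K$ in $g$ variables. Lemma~\ref{lem:C} gives
\begin{equation}\label{eq:D}
D=da_{K+1}-a_{K+2}-a_K+1\,,\qquad\max(a_K,5K)\leq D\leq2g^2a_K\,.
\end{equation}
From $a_K=\prod_{i=1}^d(K-1+i)/i$ we also get
\begin{equation}\label{eq:B}
D\geq(K/d)^gB\,,\qquad D\geq(K/d)^d\,.
\end{equation}

Let $\Sel(V_k)\subseteq\HH^1(G_{\Q,T};V_k)$ consist of the classes which are crystalline at $p$ and trivial at each $\ell\in T\setminus(S\cup\{p\})$. Our aim in this section is to compare
\[
D_\loc=\sum_{k=2}^{K+1}\dim\HH^1_f(G_p;V_k)\qquad\text{and}\qquad D_\glob=\sum_{k=2}^{K+1}\dim\Sel(V_k)\,.
\]

\subsection{The local dimensions}

As a representation of $\GSp(V_1)$, each $V_k$ is a direct summand of $V_1^{\otimes k}$. So it is pure of weight $-k$ at every prime, in the sense of weight--monodromy. It follows that
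\begin{equation}\label{eq:vanish}
V_k^{G_\ell}=0\quad(\ell\neq p)\,,\qquad\sD_\cris(V_k)^{\varphi=1}=0\,.
\end{equation}
Hence $\HH^1_f(G_p;V_k)\cong\sD_\dR(V_k)/F^0$. For $\ell\neq p$, local duality and the Euler characteristic formula give $\dim\HH^1(G_\ell;V_k)=\dim\Hom_{G_\ell}(V_k,\Q_p(1))$. This vanishes for $k=1$, so $\dim\Sel(V_1)=r$.

\begin{lemma}\label{lem:local}
Let $\sigma$ be a complex conjugation and let $\ell\neq p$. Then
\[
D_\loc\geq D-g^2B\,,\qquad\sum_{k=2}^{K+1}\dim V_k^\sigma\geq\frac{D-B}2\,,\qquad\sum_{k=2}^{K+1}\dim\HH^1(G_\ell;V_k)\leq6g^4B\,.
\]
\end{lemma}

\begin{proof}
The space $W=F^0\sD_\dR(V_1)$ has dimension $g$, and $F^0\sD_\dR(V_{k+2})$ is a quotient of $\Sym^kW\otimes\bigwedge^2W$. This proves the first inequality.

The trace of $\sigma$ on $E$ is zero, and its trace $\tau_k$ on $A_k$ is the coefficient of $x^k$ in $(1-x^2)^{-g}$. By Lemma~\ref{lem:C}, its trace on $C_k$ is $\tau_k-\tau_{k+2}$. These sum over $k<K$ to $1-\tau_K-\tau_{K+1}\geq-B$, which proves the second.

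The eigenvalues on $V_1$ of a Frobenius at $\ell$ have weights $0$, $-1$ or $-2$, and at most $g$ have weight $0$. A monomial of weight at least $-2$ in these eigenvalues has at most two factors of non-zero weight. So the weight $-2$ part of $\bigoplus_{k<K}\Sym^kV_1\otimes\bigwedge^2V_1$ has dimension at most $B\binom{d+2}2\binom d2\leq6g^4B$. This proves the third.
\end{proof}

\subsection{The global dimensions}

Under the Bloch--Kato Conjecture, the comparison follows at once, as in \cite[\S2]{BCL}.

\begin{proposition}\label{prop:gapBK}
If Conjecture~\ref{conj:BK} holds, then $D_\loc-D_\glob\geq D/2-6g^4(s+1)B$.
\end{proposition}

\begin{proof}
Since $V_k^{G_\Q}=0$, Poitou--Tate duality \cite[II.2.2.2]{FPR} gives
\[
\dim\HH^1_f(G_\Q;V_k)\leq\dim\HH^1_f(G_\Q;V_k^\vee(1))+\dim\HH^1_f(G_p;V_k)-\dim V_k^\sigma\,.
\]
The first term on the right vanishes for $k\geq2$. A class in $\Sel(V_k)$ which is trivial at all primes of $S$ lies in $\HH^1_f(G_\Q;V_k)$. Now apply Lemma~\ref{lem:local}.
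\end{proof}

For the unconditional comparison, we set
\[
\beta=\log_pN+2g^2\,,\qquad n=\lceil400g^2\beta\rceil\,,\qquad q=p^n\,.
\]
Here $\log_p$ is the real logarithm to base $p$. The rest of this section proves the following.

\begin{theorem}\label{thm:gap}
If $K=q^{28g}$, then $D_\loc-D_\glob\geq D/(50g^2)$.
\end{theorem}

We write $\len$ for the length of a $\Z_p$-module. The arithmetic input is the next lemma, in which the coefficient $1/2$ is essential.

\begin{lemma}\label{lem:class}
Let $i\geq2$ and $L_i=\Q(J[p^i])$. Then
\[
\len\HH^2(G_{L_i,T};\mu_{p^{2i}})\leq[L_i:\Q]\cdot\bigl(i/2+3\beta+\log_2(i+1)\bigr)\,.
\]
\end{lemma}

\begin{proof}
The field $L_i$ contains $\mu_{p^i}$, so is totally imaginary. By the Kummer sequence, the left-hand side is at most $\log_ph+2i\cdot\#T_i$, where $h$ is the class number and $T_i$ is the set of primes of $L_i$ above $T$.

The residue degree $f$ at $\ell\mid N$ satisfies $\ell^f\equiv1\bmod p^i$, so $1/f\leq(\log_p\ell)/i$. The ramification index at $p$ is at least $p^{i-1}\geq i$. Thus $2i\cdot\#T_i\leq2(\log_pN+1)[L_i:\Q]$.

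Normalise valuations by $v_\ell(\ell)=1$. As $J[p^i]$ extends to a finite flat group scheme over $\Z_p$ killed by $p^i$, Fontaine's theorem \cite{Fon} bounds the valuation of the different at $p$ by $i+1/(p-1)$. At $\ell\mid N$ this valuation is at most $1+v_\ell(e_\ell)$, where $e_\ell$ is the ramification index \cite[III, \S6]{Ser}. The product $\prod_{\ell\mid N}\ell^{v_\ell(e_\ell)}$ divides the prime-to-$p$ part of $\#\GSp_{2g}(\F_p)$, which is less than $p^{g^2+g+1}$. Hence the absolute value $\mathfrak d$ of the discriminant satisfies $\log_p\mathfrak d\leq(i+\beta)[L_i:\Q]$.

Every ideal class contains an integral ideal of norm at most $\mathfrak d^{1/2}$, so
\[
h\leq\mathfrak d^{(1+1/i)/2}\zeta_{L_i}(1+1/i)\leq\mathfrak d^{(1+1/i)/2}(i+1)^{[L_i:\Q]}\,.
\]
It remains to note that $\frac12(1+1/i)(i+\beta)+2(\log_pN+1)\leq i/2+3\beta$.
\end{proof}

Put $F=L_2$, $L=L_n$, $\Delta=\Gal(L/\Q)$ and $c=\dim\HH^2(G_{F,T};\F_p)$. The groups $G_{F,T}$ and $G_{L,T}$ have $p$-cohomological dimension at most $2$ \cite[VIII, \S3]{NSW}, so their $\HH^2$ is right exact. Since $\beta\geq8$ and $\log_2(n+1)\leq2\beta$, Lemma~\ref{lem:class} gives
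\begin{equation}\label{eq:class}
c\leq4\beta p^{8g^2}\leq p^{5\beta}\,,\qquad\len\HH^2(G_{L,T};\mu_{q^2})\leq\#\Delta\cdot\frac n2\Bigl(1+\frac1{40g^2}\Bigr)\,.
\end{equation}
In particular $c,d\leq q^{1/300}$. We use this freely to absorb small errors.

In what follows, a \emph{module} is a finitely generated $\Z_p$-module with a continuous action of $\Gal(\Q(J[p^\infty])/\Q)$, and a \emph{lattice} is a non-zero torsion-free module. Define
\[
\cH(M)=\HH^2(G_{F,T};M)_{\Gal(F/\Q)}\,.
\]
This functor is right exact, even when $p=2$, and has the following properties.
\begin{itemize}
\item[(H1)] The $\Z_p$-module $\cH(M)$ is finitely generated, of rank $\dim\HH^2(G_{\Q,T};M\otimes\Q_p)$. Since $\cH(M/p^t)=\cH(M)/p^t$, the ratio $\len\cH(M/p^t)/t$ is non-increasing in $t$ and is at least this rank.
\item[(H2)] If $M$ is finite, then $\len\cH(M)\leq c\len M$. Indeed, $G_{F,T}$ acts on $M$ through a $p$-group.
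\item[(H3)] If $M$ is finite and $\Sigma$ is a finite $\Delta$-set, then
\[
\len\cH(M\otimes\Z_p[\Sigma])\leq\#(\Delta\backslash\Sigma)\cdot\len\HH^2(G_{L,T};M)\,.
\]
Indeed, corestriction from $L$ to $F$ is surjective on $\HH^2$, so $\cH(M\otimes\Z_p[\Sigma])$ is a quotient of $(\HH^2(G_{L,T};M)\otimes\Z_p[\Sigma])_\Delta$.
\end{itemize}

Put $\Omega(K)=(d-2)K^d/d!$. By \eqref{eq:a} and \eqref{eq:D}, for $K\geq q$ we have
\begin{equation}\label{eq:Omega}
1-q^{-1/2}\leq\frac{D(K-1)}{\Omega(K)}\leq\frac{D(K)}{\Omega(K)}\leq1+q^{-1/2}\,.
\end{equation}
For a lattice $M$ and an integer $t\geq1$, consider the normalised length
\[
\phi(M;t,K)=\frac1{t\cdot\rk M\cdot\Omega(K)}\sum_{k<K}\len\cH(M\otimes C_k/p^t)\,.
\]
We want to push $\phi(\Z_p;t,K)$ below $1/2$. We first do this with $\Z_p$ replaced by a tensor power of the permutation lattice $P=\Z_p[E/qE]$.

\subsection{A saving modulo $q^2$}

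\begin{lemma}\label{lem:saving}
If $K\geq q$, then
\[
\sum_{k<K}\len\HH^2(G_{L,T};C_k/q^2)\leq\Bigl(2-\frac1{5g^2}\Bigr)\cdot D(K)\cdot\len\HH^2(G_{L,T};\mu_{q^2})\,.
\]
\end{lemma}

\begin{proof}
Write $H^i=\HH^i(G_{L,T};\Z/q)$, $\lambda_1=\len H^2$ and $\lambda_2=\len\HH^2(G_{L,T};\mu_{q^2})$. Then $\lambda_1\leq\lambda_2$, because $\mu_q\subset L$. For a linear map $\delta$, write $|\delta|$ for the length of its image.

The group $G_{L,T}$ acts on $E/q^2$ by $1+qx$, where $x$ is a homomorphism from $G_{L,T}$ to $\mathfrak{gsp}(E)/q$. Let $M$ be a $\Z_p$-free algebraic representation of the group scheme $\GSp(E)$. The sequence $0\to M/q\to M/q^2\to M/q\to0$ has a connecting map $\delta_M\colon H^1\otimes M\to H^2\otimes M$, and
\begin{equation}\label{eq:connecting}
\len\HH^2(G_{L,T};M/q^2)=2\lambda_1\rk M-|\delta_M|\,.
\end{equation}
Write $x=\sum x_jY_j$ in a basis $(Y_j)$ of $\mathfrak{gsp}(E)$, with $x_j\in H^1$. Taking the coboundary of a lifted cocycle shows that
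\[
\delta_M=\delta_{\Z_p}\otimes1+\sum_j(x_j\cup-)\otimes Y_j\,.
\]

Choose a basis $e_1,\dots,e_d$ of $E$ in which the Weil pairing is antidiagonal. Let $\epsilon_i$ be the weight of $e_i$ under the diagonal torus. Take $(Y_j)$ to consist of root vectors and a basis of the Lie algebra of the torus. In the weight decomposition $M=\bigoplus M_\mu$, the diagonal blocks of $\delta_M$ have the form $\delta(\mu)\otimes1$. Here $\delta(\mu)\colon H^1\to H^2$ is an affine-linear function of $\mu$ which does not depend on $M$. The other non-zero blocks join weights differing by a root. For the similitude character $\chi$, equation \eqref{eq:connecting} gives $|\delta(\chi)|=2\lambda_1-\lambda_2$.

Every root has the form $\epsilon_i-\epsilon_j$ with $i\neq j$, so its pairing with the cocharacter $\operatorname{diag}(z,z^2,\dots,z^d)$ is non-zero modulo $d$. Sort the weights into $d$ classes according to this pairing modulo $d$. The block of $\delta_M$ belonging to any one class is then block diagonal, and therefore
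\[
|\delta_M|\geq\frac1d\sum_\mu\rk M_\mu\cdot|\delta(\mu)|\,.
\]

The weights $\epsilon_1,\dots,\epsilon_{g+1}$ generate the character group. So for every $\mu$, the map $\delta(\chi)$ is an integer combination of $\delta(\mu)$ and the $\delta(\mu+\epsilon_i)$ with $i\leq g+1$, and
\[
|\delta(\chi)|\leq|\delta(\mu)|+\sum_{i=1}^{g+1}|\delta(\mu+\epsilon_i)|\,.
\]
Multiply by $\rk C_{k,\mu}$ and sum over $\mu$ and $k<K-1$. Multiplication by $e_i$ is injective on $C$, so $\rk C_{k,\mu}\leq\rk C_{k+1,\mu+\epsilon_i}$. We obtain
\[
D(K-1)\cdot|\delta(\chi)|\leq(g+2)d\sum_{k<K}|\delta_{C_k}|\leq4g^2\sum_{k<K}|\delta_{C_k}|\,.
\]
By \eqref{eq:Omega}, it follows that $\sum_{k<K}|\delta_{C_k}|\geq D(K)(2\lambda_1-\lambda_2)/(5g^2)$. Substituting in \eqref{eq:connecting} and using $\lambda_1\leq\lambda_2$ proves the lemma.
\end{proof}

\begin{corollary}\label{cor:base}
If $K\geq q$, then $\phi(P^{\otimes9g};2n,K)\leq\frac12-\frac3{100g^2}$.
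\end{corollary}

\begin{proof}
We have $P^{\otimes9g}=\Z_p[\Sigma]$ with $\Sigma=(E/q)^{9g}$, and $\Delta$ acts faithfully on $E/q$. The group $E/q$ has at most $p^{dj}$ subgroups of order $p^j$, as one sees by building composition series. So it has at most $p^{2dj}$ endomorphisms with image of order $p^j$. By Burnside's lemma,
\[
\frac{\#(\Delta\backslash\Sigma)\cdot\#\Delta}{\#\Sigma}=\sum_{\gamma\in\Delta}\bigl(\#\im(\gamma-1)\bigr)^{-9g}\leq\sum_{j\geq0}p^{-5gj}\leq1+\frac1{100g^2}\,.
\]
Combining this with (H3), Lemma~\ref{lem:saving}, \eqref{eq:class} and \eqref{eq:Omega} bounds $\phi(P^{\otimes9g};2n,K)$ by
\[
\frac12\Bigl(1+\frac1{100g^2}\Bigr)\Bigl(1-\frac1{10g^2}\Bigr)\Bigl(1+\frac1{40g^2}\Bigr)(1+q^{-1/2})\leq\frac12-\frac3{100g^2}\,.\qedhere
\]
\end{proof}

\subsection{Removing the permutation lattices}

The next proposition removes one factor $P$, at the cost of multiplying $t$ and $K$ by fixed powers of $q$.

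\begin{proposition}\label{prop:step}
Let $M$ be a lattice, let $t\geq q^2$ be a power of $q$, and let $K$ be a positive multiple of $q^2t$. Then
\[
\phi(M;q^3t,K)\leq\phi(M\otimes P;t,K/q)+q^{-1/2}\,.
\]
\end{proposition}

\begin{proof}
Put $w=q^2t=p^u$ and $\Omega_0=K^d/d!$. Note that $u\leq2\log_2t\leq t/q$. For a finite module $Z$, put $h(Z)=\len\cH(M\otimes Z)/\rk M$. The function $h$ is subadditive in right exact sequences, does not increase on passing to a quotient, and satisfies $h(Z)\leq c\len Z$.

Let $\Lambda=\Z_p[[E]]$ be the completed group ring of the additive group $E$. It is a power series ring in the elements $[e_\nu]-1$, where $(e_\nu)$ is a basis of $E$. Let $I$ be its augmentation ideal and let $Q=\ker(\Lambda\to P)$. The elements $[qe_\nu]-1$ form a regular sequence generating $Q$. Hence $e\mapsto[qe]-1$ induces Galois-equivariant isomorphisms
\[
P\otimes A_i\cong Q^i/Q^{i+1}\,.
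\]
So $\Lambda/I^i$ and $\Lambda/Q^i$ are $\Z_p$-free, of ranks $a_i$ and $q^da_i$. Denote images in $\Lambda/p^t$ by a bar. Since $Q\subseteq I^q+p\Lambda$, we have
\begin{equation}\label{eq:ideals}
\bar Q^{\,i+t-1}\subseteq\bar I^{\,qi}\qquad(i\geq0)\,.
\end{equation}

Fix $k\in\{0,w,\dots,K-w\}$, and put $C_{[k]}=\bigoplus_{k\leq i<k+w}C_i$. We first replace $C_{[k]}$ by another lattice, and then filter that lattice using $Q$.

\smallskip
\emph{Changing the lattice.} There is an equivariant ring homomorphism
\[
\ch\colon\Lambda\to\prod_iA_i\otimes\Q_p\,,\qquad[e]\mapsto\exp(e)\,.
\]
Consider the induced map from $I^k/I^{k+w}$ to $\bigoplus_{k\leq i<k+w}A_i\otimes\Q_p$. Its matrix in the monomial bases is unipotent. As $v_p((i+1)!)\leq i$, the entries raising degree by $i$ lie in $p^{-i}\Z_p$, and the same then holds for the inverse matrix. Let $C'$ be the image of $I^k\otimes C_0$ in $C_{[k]}\otimes\Q_p$, under $\ch$ followed by multiplication and truncation. We have shown that $p^wC'\subseteq C_{[k]}$ and $p^wC_{[k]}\subseteq C'$. So the cokernel of $p^w\colon C'\to C_{[k]}$ has length at most $2w\rk C_{[k]}$. Putting $Z=C'/p^t$ and using (H1), we get
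\begin{equation}\label{eq:step1}
\frac{h(C_{[k]}/p^{qw})}{qw}\leq\frac{h(Z)}t+\frac{2c}q\rk C_{[k]}\,.
\end{equation}

\smallskip
\emph{Changing the filtration.} Since $\bar I^k=I^k/p^tI^k$, there is a surjection $\pi\colon\bar I^k\otimes C_0\to Z$. It kills $\bar I^{k+w}\otimes C_0$. Put $j=k/q+t$. By \eqref{eq:ideals} we have $\bar Q^{j-1}\subseteq\bar I^k$, so we may define $Z^i=\pi(\bar Q^i\otimes C_0)$ for $i\geq j$. Again by \eqref{eq:ideals}, $Z^{j+w/q}=0$. Using \eqref{eq:a} and $k+2qt\leq K$, we find
\begin{equation}\label{eq:step2}
\frac{h(Z/Z^j)}t\leq cb(q^da_j-a_k)\leq cb\,\frac{(k+2qt)^d-k^d}{d!}\leq cb\,\frac{2qtd}K\,\Omega_0\,.
\end{equation}

For $i\geq j$, the module $Z^i/Z^{i+1}$ is a quotient of $(P\otimes A_i\otimes C_0)/p^t$. We claim that $p^u(P\otimes\cR_i)$ maps to zero in it. Define
\[
l_\nu=p^u\sum_{m=1}^w\frac{(-1)^{m-1}}m([qe_\nu]-1)^m\in Q\,.
\]
Then $l_\nu\equiv p^u([qe_\nu]-1)\bmod Q^2$, and $\ch(l_\nu)$ equals $p^uqe_\nu$ up to terms of degree greater than $w$. Let $\sum e_\nu\otimes y_\nu\in\cR_1$ and $x\in\bar Q^{i-1}$. Since $x$ lifts to $I^k$, the map $\pi$ kills $\sum xl_\nu\otimes y_\nu\in\bar Q^i\otimes C_0$. The class of this element in $(P\otimes A_i\otimes C_0)/p^t$ is $p^ux\sum e_\nu\otimes y_\nu$. As $\cR$ is generated by $\cR_1$, the claim follows.

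Thus $Z^i/Z^{i+1}$ is an extension of a quotient of $P\otimes C_i/p^t$ by a quotient of $P\otimes\cR_i/p^u$. This gives
\begin{equation}\label{eq:step3}
\frac{h(Z^i/Z^{i+1})}t\leq\frac{h(P\otimes C_i/p^t)}t+\frac{cb}q\,q^d\rk A_i\,.
\end{equation}

\smallskip
\emph{Summing over $k$.} There are $K/w$ values of $k$, and the ranges $j\leq i<j+w/q$ partition the range $t\leq i<K/q+t$. By \eqref{eq:a},
\[
a_K\leq2\Omega_0\,,\qquad\Omega_0\leq q^da_{K/q}\leq q^da_{K/q+t}\leq(1+4d/q)\Omega_0\,.
\]
We measure errors in units of $cb\Omega_0/q$. The last terms of \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} contribute in total at most $4$, $2d$ and $2$ units respectively. By (H2), the terms $h(P\otimes C_i/p^t)/t$ with $i\geq K/q$ contribute at most $4d$ units. Therefore
\[
\sum_{i<K}\frac{h(C_i/p^{qw})}{qw}\leq\sum_{i<K/q}\frac{h(P\otimes C_i/p^t)}t+\frac{(6d+6)cb}q\,\Omega_0\,.
\]
Dividing by $\Omega(K)=\rk P\cdot\Omega(K/q)$ completes the proof.
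\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Put $t_i=q^{2+3i}$ and $K_i=q^{19g+i}$, so that $K=K_{9g}$. For $0\leq i<9g$, the integer $q^2t_i$ divides $K_{i+1}$. Apply Proposition~\ref{prop:step} $9g$ times, and then (H1) and Corollary~\ref{cor:base}. This gives
\[
\phi(\Z_p;t_{9g},K)\leq\phi(P^{\otimes9g};t_0,K_0)+9gq^{-1/2}\leq\frac12-\frac3{100g^2}+9gq^{-1/2}\,.
\]
By (H1) and \eqref{eq:Omega}, we deduce that
\[
\sum_{k=2}^{K+1}\dim\HH^2(G_{\Q,T};V_k)\leq\Bigl(\frac12-\frac1{40g^2}\Bigr)D\,.
\]
The global Euler characteristic formula reads
\begin{equation}\label{eq:euler}
\dim\HH^1(G_{\Q,T};V_k)=\dim\HH^2(G_{\Q,T};V_k)+\dim V_k-\dim V_k^\sigma\,.
\end{equation}
With Lemma~\ref{lem:local}, it yields $D_\loc-D_\glob\geq D/(40g^2)-(g^2+1)B$. By \eqref{eq:B}, this is at least $D/(50g^2)$.
\end{proof}

\section{Proof of the main theorem}

Let $\Sel_U\subseteq\HH^1(G_{\Q,T};U)$ be the Selmer scheme of \cite{BDKW}. It parametrises the classes which are crystalline at $p$ and which, at each $\ell\neq p$, come from $X(\Q_\ell)$. The image of $X(\Q_\ell)$ in $\HH^1(G_\ell;U)$ has at most $n_\ell$ elements \cite[\S1.2, \S6]{Bet}; see also \cite{BeD}. So these classes are trivial at every $\ell\notin S\cup\{p\}$. This is all we use about the conditions away from $p$.

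The locus $X(\Q_p)_U$ consists of the points whose class in $\HH^1_f(G_p;U)$ lies in the Zariski closure of the image of $\Sel_U$. It contains $X(\Q_p)_\infty$. The following theorem turns the estimates of the last section into bounds on its size.

\begin{theorem}\label{thm:count}
Let $K\geq d$ and $0<\eta\leq1$. Suppose that $D_\loc-D_\glob\geq\eta D$ and $D\geq(4(r+1)/\eta)^2$. Then
\[
\#X(\Q_p)_U\leq\#X(\F_p)\cdot\exp\bigl(128\,\eta^{-1}(r+1)\log^2D\bigr)\,.
\]
\end{theorem}

We rely on the standard description of the local Selmer scheme. Let $U^\dR$ be the quotient of the de Rham fundamental group corresponding to $U$. Its Lie algebra is $\fu_\dR=\sD_\dR(\fu)$.

\begin{fact}[{\cite[Theorem~1, \S\S1--2]{Kim09}, \cite[\S1]{Kim12}}]\label{fact:kim}
\leavevmode
\begin{enumerate}
\item There is an isomorphism of schemes $\log_\BK\colon\HH^1_f(G_p;U)\to U^\dR/F^0$. If $R$ is a finite $\Q_p$-algebra, then a crystalline cocycle $\xi\colon G_p\to U(R)$ can be written as $\xi(\gamma)=\alpha^{-1}\gamma(\alpha)=\alpha'^{-1}\gamma(\alpha')$, with $\alpha\in U(\sB_\cris^{\varphi=1}\otimes R)$ and $\alpha'\in U(\sB_\dR^+\otimes R)$. Its image under $\log_\BK$ is the coset of $\alpha\alpha'^{-1}$.
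\item De Rham paths form a right $U^\dR$-torsor $\mathcal P$ with connection on $X_{\Q_p}$, containing an algebraic $F^0U^\dR$-torsor $F^0\mathcal P$. On each residue disc, the Frobenius-invariant paths $p^\varphi$ form a horizontal section. The class of $x\in X(\Q_p)$ has logarithm $j(x)=(p_x^\varphi)^{-1}p_x^H$, for any $p_x^H\in F^0\mathcal P_x$. The image under $j$ of each residue disc is Zariski-dense in $U^\dR/F^0$.
\end{enumerate}
\end{fact}

\subsection{The shape of the localisation map}

We keep track of degrees by restricting the coefficients of cocycles. This is a variant of the filtered cohomology of \cite[\S2]{Bet}. A \emph{flag} in a commutative $\Q_p$-algebra $R$ is a sequence $R_\bullet=(R_1,\dots,R_{K+1})$ of finite-dimensional subspaces with $1\in R_1$ and $R_1R_k\subseteq R_{k+1}$. Because $[\fu^2,\fu^2]=0$, the subspace $\sum_kR_k\otimes\fu^k$ is a Galois-stable Lie subalgebra of $R\otimes\fu$. Write $U\langle R_\bullet\rangle$ for the corresponding unipotent group over $\Q_p$, and also for its group of $\Q_p$-points inside $U(R)$. Define $U^\dR\langle R_\bullet\rangle$ in the same way.

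\begin{lemma}\label{lem:descent}
Let $R_\bullet$ be a flag in a finite $\Q_p$-algebra $R$. Let $(\Gamma,\sB)$ be one of $(G_p,\sB_\cris^{\varphi=1})$, $(G_p,\sB_\dR^+)$, or $(G_\ell,\Q_p)$ with $\ell\neq p$. Suppose that a cocycle $\xi\colon\Gamma\to U\langle R_\bullet\rangle$ has the form $\xi(\gamma)=\alpha^{-1}\gamma(\alpha)$ with $\alpha\in U(\sB\otimes R)$. Then $\alpha$ can be chosen in $U\langle R_\bullet\rangle(\sB)$.
\end{lemma}

\begin{proof}
The map $(\sB\otimes\fu^k)^\Gamma\to(\sB\otimes V_k)^\Gamma$ is surjective. For $\sB_\dR^+$ this holds because $F^0\sD_\dR$ is exact on de Rham representations. In the other cases the target vanishes by \eqref{eq:vanish}.

Put $H_k=U\langle R_1,\dots,R_{k-1},R,\dots,R\rangle$. Then $H_{k+1}$ is normal in $H_k$, with quotient $(R/R_k)\otimes V_k$. Suppose that $\alpha\in H_k(\sB)$, as holds for $k=1$. Since $\xi$ takes values in $H_{k+1}$, the image of $\alpha$ in $\sB\otimes(R/R_k)\otimes V_k$ is $\Gamma$-invariant. It therefore lifts to an invariant element $\alpha_0\in H_k(\sB)$. Replace $\alpha$ by $\alpha_0^{-1}\alpha\in H_{k+1}(\sB)$ and continue.
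\end{proof}

\begin{lemma}\label{lem:flag}
Let $R$ be a non-zero finite $\Q_p$-algebra. Every point of $\Sel_U(R)$ is represented by a cocycle with values in $U\langle R_\bullet\rangle$, for some flag satisfying
\[
\dim R_1\leq r+1\,,\qquad\dim(R_k/R_1R_{k-1})\leq\dim\Sel(V_k)\quad(k\geq2)\,.
\]
The image of this point in $(U^\dR/F^0)(R)$ is represented by an element of $U^\dR\langle R_\bullet\rangle$.
\end{lemma}

\begin{proof}
Suppose that $R_1,\dots,R_{k-1}$ have been chosen, and that the point is represented by a cocycle $\xi$ with values in the group $H_k$ of the previous proof. Put $R'=R_1R_{k-1}$, or $R'=\Q_p$ if $k=1$. There is an equivariant surjective homomorphism $\pi\colon H_k\to(R/R')\otimes V_k$. By Lemma~\ref{lem:descent}, applied to $H_k$, the class of $\pi\circ\xi$ lies in $(R/R')\otimes\Sel(V_k)$.

This class lies in $(R_k/R')\otimes\Sel(V_k)$ for some subspace $R_k\supseteq R'$ with $\dim R_k/R'\leq\dim\Sel(V_k)$. After twisting $\xi$ by an element of $H_k$, we may assume that $\pi\circ\xi$ takes values in $(R_k/R')\otimes V_k$. Then $\xi$ takes values in $H_{k+1}$, and the first assertion follows by induction.

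By Lemma~\ref{lem:descent}, both $\alpha$ and $\alpha'$ in Fact~\ref{fact:kim}(1) can be taken to be points of $U\langle R_\bullet\rangle$. So $\alpha\alpha'^{-1}$ lies in $U\langle R_\bullet\rangle(\sB_\dR)^{G_p}=U^\dR\langle R_\bullet\rangle$.
\end{proof}

Choose a vector space decomposition $\fu_\dR=\bigoplus_k(\mathfrak c_k\oplus\mathfrak f_k)$ which splits the descending central series and has $F^0\fu_\dR=\bigoplus\mathfrak f_k$.

\begin{lemma}\label{lem:coordinates}
The exponential induces an isomorphism $\bigoplus\mathfrak c_k\cong U^\dR/F^0$. Let $y_1,\dots,y_{D_\loc}$ be linear coordinates on $\bigoplus_{k\geq2}\mathfrak c_k$, viewed as functions on $U^\dR/F^0$. Then $y_i(u)\in R_{K+1}$ for every flag $R_\bullet$ and every $u\in U^\dR\langle R_\bullet\rangle$.
\end{lemma}

\begin{proof}
We show that $u=\exp(x)\exp(x')$ with $x\in\bigoplus R_k\otimes\mathfrak c_k$ and $x'\in\bigoplus R_k\otimes\mathfrak f_k$. Suppose that this holds modulo $\fu_\dR^k$. Then $\log u-\log(\exp(x)\exp(x'))$ lies in $\sum_{i\geq k}R_i\otimes\fu_\dR^i$. Adding its components in $R_k\otimes\mathfrak c_k$ and $R_k\otimes\mathfrak f_k$ to $x$ and $x'$ gives the equality modulo $\fu_\dR^{k+1}$. The same induction, with no restriction on coefficients, shows that every point of $U^\dR$ has a unique factorisation of this form. Both assertions follow.
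\end{proof}

\subsection{An equation of small degree}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $m=\lfloor4r\eta^{-1}\log D\rfloor+1$. Then
\[
m\leq4(r+1)\eta^{-1}\log D\leq D\,.
\]
Let $\mathcal Y$ be the space of polynomials of degree at most $m$ in the $y_i$. It has dimension $\binom{D_\loc+m}m$. We claim that some non-zero $f\in\mathcal Y$ vanishes on the image of $\Sel_U$.

Take any non-empty finite set of closed points of $\Sel_U$, and let $R$ be the product of their residue fields. Apply Lemma~\ref{lem:flag} to the resulting $R$-point. By Lemma~\ref{lem:coordinates}, the evaluation map $\mathcal Y\to R$ lands in the span of the $m$-fold products of elements of $R_{K+1}$. Such products are polynomials of degree at most $m(K+1)$ in $r$ fixed elements of $R$, and of degree at most $m$ in $D_\glob$ further elements. The image of $\mathcal Y$ therefore has dimension at most
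\[
(m(K+1)+1)^r\binom{D_\glob+m}m\leq D^{2r}\binom{D_\glob+m}m\,.
\]
On the other hand,
\[
\binom{D_\glob+m}m\Big/\binom{D_\loc+m}m=\prod_{i=1}^m\frac{D_\glob+i}{D_\loc+i}\leq\Bigl(1-\frac\eta2\Bigr)^m<D^{-2r}\,.
\]
So evaluation has a non-zero kernel. These kernels shrink as the finite set grows, and $\mathcal Y$ is finite-dimensional, so they contain a common non-zero element $f$. This proves the claim. The function $f\circ j$ vanishes on $X(\Q_p)_U$, and by Fact~\ref{fact:kim}(2) it does not vanish identically on any residue disc.

Next, let $\mathcal F\subseteq\mathcal O(U^\dR)$ be the span of the right translates of $f$. To bound its dimension, take $R=\mathcal O(U^\dR)$ and let $u\in U^\dR(R)$ be the tautological point. Let $R_1$ be spanned by $1$ and the $d$ coordinates of $\log u$ in $\mathfrak c_1\oplus\mathfrak f_1$. For $k\geq2$, let $R_k$ be spanned by $R_1R_{k-1}$ and the coordinates of $\log u$ in $\mathfrak c_k\oplus\mathfrak f_k$. Since $K\geq d$,
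\[
\dim R_{K+1}\leq a_{K+2}(D+1)\leq4a_K(D+1)\leq D^3\,.
\]
For every $u_0\in U^\dR(\Q_p)$ we have $uu_0\in U^\dR\langle R_\bullet\rangle$. By Lemma~\ref{lem:coordinates}, all right translates of the $y_i$ lie in $R_{K+1}$. Hence $\dim\mathcal F\leq D^{3m}$.

The bundle $\cE=\mathcal P\times^{U^\dR}\mathcal F$ carries a unipotent connection. As $f$ is $F^0$-invariant, $\psi=[p^H,f]$ is a well-defined global algebraic section of $\cE$. On a residue disc, the rule $\tau([p^\varphi,f'])=f'(1)$ defines a horizontal section of $\cE^\vee$, and $\tau(\psi)=f\circ j$. By Proposition~\ref{prop:zeroes}, each residue disc contains at most $16g^2D^{30m}\leq D^{32m}$ points of $X(\Q_p)_U$. The bound on $m$ now gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
By \eqref{eq:euler}, (H1) and (H2), we have $r\leq g+dc$. So \eqref{eq:class} gives
\begin{equation}\label{eq:rank}
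r+1\leq9g\beta p^{8g^2}\leq q\,.
\end{equation}
Take $K=q^{28g}$ and $\eta=1/(50g^2)$. The hypotheses of Theorem~\ref{thm:count} hold by Theorem~\ref{thm:gap} and \eqref{eq:rank}. We have $\log q\leq401g^2\beta\log p\leq802g^4\log(pN)$, and $D\leq K^d$ by \eqref{eq:Omega}. Thus
\[
\log D\leq56g^2\log q\leq45000\,g^6\log(pN)\,.
\]
Theorem~\ref{thm:count} now gives
\[
\#X(\Q_p)_\infty\leq\#X(\F_p)\cdot\exp\bigl(1.3\cdot10^{13}g^{14}(r+1)\log^2(pN)\bigr)\,.
\]
As $\#X(\F_p)\leq3gp$, Theorem~\ref{thm:main} follows. The corollary follows from \eqref{eq:rank} and $\beta\leq3g^2\log(pN)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BK}]
Put $Y=40g^4(r+s+1)$ and $K=d\lceil Y^{1/g}\rceil$. By \eqref{eq:B}, we have $D\geq YB$ and $D\geq Y^2$. Proposition~\ref{prop:gapBK} then shows that Theorem~\ref{thm:count} applies with $\eta=1/3$. By \eqref{eq:a} and \eqref{eq:D},
\[
D\leq2g^2(3e)^{2g}Y^2\leq e^{12g}(r+s+1)^2\,.
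\]
Substituting this into Theorem~\ref{thm:count} gives the stated bound.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:main} is unchanged if $S$ is enlarged to $T\setminus\{p\}$. So that theorem also holds for the possibly larger locus of \cite{Kim09}, in which no condition is imposed at the bad primes.
\end{remark}

\appendix

\section{Zeroes of Coleman functions}

The bound of \cite[\S5]{Bet} on the zeroes of a Coleman function grows at least exponentially with its weight, which is too large for the function $f$ above. We prove a bound in terms of the rank of the connection instead. The argument adapts the Wronskian method of Voorhoeve--van der Poorten \cite{VP} to the $p$-adic setting. The use of differential operators for such questions in Chabauty--Kim theory is due to \cite{BaD}.

\begin{proposition}\label{prop:zeroes}
Let $\cE$ be a vector bundle of rank $\rho$ with unipotent connection on $X_{\Q_p}$, and let $\psi$ be a global section of $\cE$. Let $\tau$ be a horizontal section of $\cE^\vee$ on the residue disc of a point of $X(\F_p)$. If $\tau(\psi)$ is not identically zero, then it vanishes at no more than $16g^2\rho^{10}$ of the $\Q_p$-points of the disc.
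\end{proposition}

Let $z$ be a parameter identifying the residue disc with the open unit disc, and put $\partial=z\,\mathrm d/\mathrm dz$. For a non-zero Laurent series $H=\sum h_iz^i$ converging near the circle $v_p(z)=\lambda$, put $v_\lambda(H)=\min_i(v_p(h_i)+i\lambda)$. Let $\nu(H,\lambda)$ be the largest index attaining the minimum. It is additive in products. If $H$ is analytic on the disc, it counts the zeroes with $v_p(z)\geq\lambda$. We need the following form of Rolle's theorem.

\begin{lemma}\label{lem:rolle}
Let $H$ be analytic on the annulus $\lambda\leq v_p(z)\leq\lambda+\varepsilon$, and suppose that $i=\nu(H,\lambda+\varepsilon)>0$. Then $i\leq\nu(\partial H,\lambda)+\varepsilon^{-1}\log_2i$.
\end{lemma}

\begin{proof}
Looking at the coefficient of $z^i$ in $\partial H$, we find
\begin{align*}
v_\lambda(\partial H)&\leq v_p(i)+v_{\lambda+\varepsilon}(H)-i\varepsilon\leq v_p(i)+v_{\lambda+\varepsilon}(\partial H)-i\varepsilon\\
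&\leq v_p(i)+v_\lambda(\partial H)+\varepsilon\nu(\partial H,\lambda)-i\varepsilon\,.
\end{align*}
Now use $v_p(i)\leq\log_2i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zeroes}]
We may assume that $\rho$ is minimal among all triples $(\cE,\psi,\tau)$ giving the function $f=\tau(\psi)$. Then $\psi$ lies in no proper subconnection. Choose quotient connections $\cE=\cE_\rho\to\dots\to\cE_0=0$ with $\rk\cE_k=k$. By minimality, $\tau$ does not factor through $\cE_{\rho-1}$. A unipotent connection on an open disc is trivial. So there are horizontal sections $\tau_1,\dots,\tau_\rho=\tau$ of $\cE^\vee$ on the disc whose first $k$ members form a basis of $\cE_k^\vee$. Put $f_k=\tau_k(\psi)$.

The expression $\psi\wedge\nabla\psi\wedge\dots\wedge\nabla^{k-1}\psi$ defines a global section of
\[
\det\cE_k\otimes(\Omega^1_X)^{\otimes\binom k2}\cong(\Omega^1_X)^{\otimes\binom k2}\,.
\]
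It is non-zero, because the image of $\psi$ lies in no proper subconnection of $\cE_k$. So it has $(2g-2)\binom k2$ zeroes. Write $\operatorname{Wr}$ for the Wronskian with respect to $\partial$. It follows that $W_k=\operatorname{Wr}(f_1,\dots,f_k)$ is non-zero and has at most $(2g-1)\binom k2<g\rho^2$ zeroes on the open disc. Put $W_0=1$, and put $G_k=\operatorname{Wr}(f_1,\dots,f_k,f)$ for $0\leq k<\rho$. These functions are non-zero, with $G_0=f$ and $G_{\rho-1}=W_\rho$. Jacobi's identity for Wronskians reads
\begin{equation}\label{eq:jacobi}
\partial\Bigl(\frac{G_{k-1}}{W_k}\Bigr)=\frac{W_{k-1}G_k}{W_k^2}\qquad(1\leq k<\rho)\,.
\end{equation}

The $W_k$ have fewer than $g\rho^3$ zeroes in total. So some open subinterval of $(0,1)$ of length $1/(g\rho^3)$ contains the valuation of none of these zeroes. On the corresponding annulus, every $W_k$ is a unit. Choose $\lambda_0>\dots>\lambda_{\rho-1}$ in this interval with spacing $\varepsilon=1/(g\rho^4)$. Put $\nu_k=\nu(G_k,\lambda_k)$ and $\nu^*=\max(2,\nu_0,\dots,\nu_{\rho-1})$. We claim that
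\[
\nu_{k-1}\leq\nu_k+g\rho^2+g\rho^4\log_2\nu^*\qquad(1\leq k<\rho)\,.
\]
This is clear if $\nu(G_{k-1}/W_k,\lambda_{k-1})\leq0$. Otherwise it follows from Lemma~\ref{lem:rolle} and \eqref{eq:jacobi}.

Since $\nu_{\rho-1}\leq g\rho^2$, summing gives $\nu^*\leq2g\rho^5\log_2\nu^*\leq4g\rho^5\sqrt{\nu^*}$. Hence $\nu_0\leq16g^2\rho^{10}$. Every $\Q_p$-point of the disc has $v_p(z)\geq1>\lambda_0$, so $f$ vanishes at no more than $\nu_0$ of them.
\end{proof}

\begin{thebibliography}{BDKW18}

\bibitem[BD19]{BaD} J.~S. Balakrishnan and N.~Dogra, \emph{An effective Chabauty--Kim theorem}, Compos. Math. \textbf{155} (2019).

\bibitem[BDKW18]{BDKW} J.~S. Balakrishnan, I.~Dan-Cohen, M.~Kim and S.~Wewers, \emph{A non-abelian conjecture of Tate--Shafarevich type for hyperbolic curves}, Math. Ann. \textbf{372} (2018).

\bibitem[Bet23]{Bet} L.~A. Betts, \emph{Weight filtrations on Selmer schemes and the effective Chabauty--Kim method}, Compos. Math. \textbf{159} (2023); arXiv:2106.01218.

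\bibitem[BCL22]{BCL} L.~A. Betts, D.~Corwin and M.~Leonhardt, \emph{Bounds on the Chabauty--Kim locus of hyperbolic curves}, arXiv:2206.11085.

\bibitem[BeD19]{BeD} L.~A. Betts and N.~Dogra, \emph{The local theory of unipotent Kummer maps and refined Selmer schemes}, arXiv:1909.05734.

\bibitem[Bro17]{Bro} F.~Brown, \emph{Integral points on curves, the unit equation, and motivic periods}, arXiv:1704.00555.

\bibitem[CK10]{CK} J.~Coates and M.~Kim, \emph{Selmer varieties for curves with CM Jacobians}, Kyoto J. Math. \textbf{50} (2010).

\bibitem[Col85]{Col} R.~F. Coleman, \emph{Effective Chabauty}, Duke Math. J. \textbf{52} (1985).

\bibitem[DGH21]{DGH} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. \textbf{194} (2021).

\bibitem[Fon85]{Fon} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. \textbf{81} (1985).

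\bibitem[FPR94]{FPR} J.-M. Fontaine and B.~Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato: cohomologie galoisienne et valeurs de fonctions $L$}, in Motives, Proc. Sympos. Pure Math. \textbf{55} (1994).

\bibitem[Kim09]{Kim09} M.~Kim, \emph{The unipotent Albanese map and Selmer varieties for curves}, Publ. Res. Inst. Math. Sci. \textbf{45} (2009).

\bibitem[Kim12]{Kim12} M.~Kim, \emph{Tangential localization for Selmer varieties}, Duke Math. J. \textbf{161} (2012).

\bibitem[K\"uh21]{Kuh} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[Lab70]{Lab} J.~P. Labute, \emph{On the descending central series of groups with a single defining relation}, J. Algebra \textbf{14} (1970).

\bibitem[NSW08]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem[PS04]{PS} S.~Papadima and A.~I. Suciu, \emph{Chen Lie algebras}, Int. Math. Res. Not. (2004).

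\bibitem[Ser79]{Ser} J.-P. Serre, \emph{Local Fields}, Springer, 1979.

\bibitem[VvdP75]{VP} M.~Voorhoeve and A.~J. van der Poorten, \emph{Wronskian determinants and the zeros of certain functions}, Indag. Math. \textbf{37} (1975).

\bibitem[YYZ26]{YYZ} J.~Yu, X.~Yuan and S.~Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem[Zeh26]{Zeh} S.~Zehavi, \emph{The Chabauty--Kim dimension inequality via noncommutative Iwasawa theory}, arXiv:2611.18218.

\end{thebibliography}

\end{document}
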